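# Bounded fluctuations and stable limit laws for Ising p-spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the zero-field Ising $p$-spin glass with any $p\ge3$, we prove that the variance of $\log Z_N$ is bounded in $N$ at every positive temperature. For $p\ge4$ the same holds for the ground-state energy. At low temperature, disorder chaos sets in exactly at noise level $1/N$. When the overlaps satisfy the Ghirlanda–Guerra identities, as is known for even $p$ and for generic mixtures, the normalised partition function converges to a positive stable law.

## 1. Results

Let $\Sigma_N=\{-1,1\}^N$ and $R(\sigma,\tau)=N^{-1}\sum_i\sigma_i\tau_i$. Let $H$ be the centred Gaussian process on $\Sigma_N$ with covariance $N\xi(R(\sigma,\tau))$, where
$$\xi(x)=\sum_{k\ge3}\gamma_k^2x^k,\qquad \xi(1)=1,\qquad \sum_k2^k\gamma_k^2<\infty .$$
The pure $p$-spin model is $\xi(x)=x^p$. Put
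$$Z_N=\sum_\sigma e^{\beta H(\sigma)},\qquad F_N=\log Z_N,\qquad M_N=\max_\sigma H(\sigma).$$
Let $G$ be the Gibbs measure. For $\beta=\infty$ it is the uniform measure on the maximisers of $H$.

Let $\mu$ be the Parisi measure at $\beta<\infty$. There is a critical value $\beta_c$ such that $\mu=\delta_0$ exactly when $\beta\le\beta_c$.

### Previous results

For the random energy model and its hierarchical versions, the low-temperature fluctuations of $F_N$ have order one and are described by Poisson processes. This is due to Bovier–Kurkova–Löwe [BKL], Bovier–Kurkova [BKu], and, with an external field, Bovier–Klimovsky [BK].

For Ising $p$-spin models with $p\ge3$, limit theorems are known at high temperature [BKL, BS]. At low temperature, the best upper bounds I know are of superconcentration type. They are Chatterjee's $O(N/\log N)$ for the free energy [Cha], and the bound $\operatorname{Var}M_N=o(N)$ of Chen–Handschy–Lerman for even models [CHL]. Disorder chaos is known at a fixed noise level [Cha, Che, E].

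Order-one fluctuations are known for the *spherical* pure model at zero temperature (Subag–Zeitouni [SZ]) and at very low temperature (Subag [S]). Those proofs count critical points on the sphere. The Ising model has in addition a Gardner phase with full replica symmetry breaking [Z].

Excluding linear and quadratic terms matters. With an external field the variance has order $N$ [CDP]. For $p=2$ it is $\frac16\log N+O(1)$ at $\beta_c$ [DH] and grows polynomially for $\beta>\beta_c$ [AL1]. The exact order $N^{1/3}$ is obtained in the preprint [O].

### New results

**Theorem 1 (order of the fluctuations).**

(a) For every $\beta<\infty$, $\sup_N\operatorname{Var}F_N<\infty$. If $\beta\le\beta_c$, then $\operatorname{Var}F_N\to0$. If $\beta>\beta_c$, then $\liminf_N\operatorname{Var}F_N>0$.

(b) Suppose that $\gamma_3=0$ and that $\xi$ is even or odd. This includes every pure model with $p\ge4$. Then $c\le\operatorname{Var}M_N\le C$ for all $N$.

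Here and below, $c,C>0$ depend only on $\xi$ and $\beta$ and may change from line to line.

Let $H'$ be an independent copy of $H$. For $t\in[0,1]$ put $H^t=tH+\sqrt{1-t^2}\,H'$, with Gibbs measure $G^t$. Write $\mathbb P_t,\mathbb E_t$ for the disorder-averaged law of $R=R(\sigma,\tau)$ when $(\sigma,\tau)\sim G\otimes G^t$.

**Theorem 2 (the scale of disorder chaos).** For $\beta<\infty$ and all $N,t$,
$$\mathbb E_tR^2\le C/N+Ce^{-cN(1-t)} .$$
If $\beta_c<\beta<\infty$, then $\mathbb E_{t_N}R^2\to0$ if and only if $N(1-t_N)\to\infty$. For $\beta=\infty$ and $\xi$ as in Theorem 1(b), the displayed bound holds for $\mathbb E_tR^4$.

For the limit law, let $R_{ll'}$ be the overlaps of independent samples from $G$. We say that **(GG)** holds if every subsequential limit in law of $(|R_{ll'}|)_{l\ne l'}$ has $|R_{12}|\sim\mu$ and satisfies
$$\mathbb E[f\psi(|R_{1,n+1}|)]=\frac1n\mathbb Ef\;\mathbb E\psi(|R_{12}|)+\frac1n\sum_{l=2}^n\mathbb E[f\psi(|R_{1l}|)] .\tag{1}$$
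Here $n\ge2$, the functions $f,\psi$ are bounded and measurable, and $f$ depends on the absolute overlaps of the first $n$ samples.

**Theorem 3 (limit law).** Let $\beta_c<\beta<\infty$ and assume (GG). Then $m=\mu(\{0\})$ lies in $(0,1)$. Let $T>0$ satisfy $\mathbb Ee^{-zT}=e^{-z^m}$ for $z\ge0$. Then
$$F_N-\mathbb EF_N\longrightarrow\log T-\mathbb E\log T$$
in the quadratic Wasserstein distance $W_2$. In particular,
$$\lim_N\operatorname{Var}F_N=\frac{\pi^2}{6}\Big(\frac1{m^2}-1\Big).$$

Condition (GG) is known in two cases.

* **Generic mixtures**, meaning that $\sum 1/k=\infty$ over the even $k$ with $\gamma_k\neq0$. For each such $k$, identity (1) holds for $\psi(x)=x^k$, and the $k$-th moment of $R_{12}$ converges to that of $\mu$ [P1, §3.7]. Müntz's theorem then gives (GG).
* **Pure models with even $p$.** Aronow and Lopatto prove in the preprint [AL2] that, for even models at zero field, $|R_{12}|$ converges in law to $\mu$ and the Ghirlanda–Guerra identities hold.

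Thus Theorem 3 covers the whole low-temperature phase for even $p\ge4$, including the Gardner phase. The preprint [AL2] is used only for this application. I do not prove (GG) for pure odd $p$, the ground-state bound for $p=3$, or a limit law for $M_N$.

### Method

Our first step resembles the method of [BK], which builds on Derrida and Gardner. Gauge invariance turns an overlap constraint into a magnetisation constraint. One slices the partition function by magnetisation and weighs the Cramér entropy of each slice against its energy.

We also use gauge invariance, and slice two correlated copies of the model by overlap. The slice with overlap $u$ costs entropy $Nu^2/2$ and gains energy only $O(N|u|^3)$. Small nonzero overlaps are therefore forbidden, and a squaring argument turns this gap into chaos at scale $1/N$. As in [BK], the limit law comes from a Poisson process of coarse-grained blocks.

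Overlap gaps for even $p$ were obtained by other means in [CGPR]. The squaring argument is inspired by Huang and Sellke's use of reversibility [HS]. The use of hypercontractivity and log-convexity in $t$ follows Chatterjee [Cha].

## 2. Preliminaries

We have $|\xi(x)|\le|x|^3$ and $|\xi'(x)|\le Cx^2$ on $[-1,1]$, and $\mathbb E\max|H|\le CN$. In upper bounds we may assume that $N$ is large.

For $S\subset\{1,\dots,N\}$ let $\sigma_S=\prod_{i\in S}\sigma_i$. Expanding powers of $R$ gives $N\xi(R(\sigma,\tau))=\sum_SJ_S^2\sigma_S\tau_S$ with deterministic $J_S\ge0$. So we may write
$$H(\sigma)=g\cdot J(\sigma),\qquad J(\sigma)=(J_S\sigma_S)_S,$$
where $g$ is a standard Gaussian vector. Define $g'$ and $g^t$ accordingly.

*Gauge invariance* says that $H(\rho\,\cdot)$ has the law of $H$ for each $\rho\in\Sigma_N$, where products are coordinatewise. In particular $\mathbb EG(\sigma)=2^{-N}$.

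If $f$ is Lipschitz with normalised Hermite coefficients $\hat f(\alpha)$, then
$$\mathbb Ef(g)f(g^t)=\sum_\alpha\hat f(\alpha)^2t^{|\alpha|},\qquad \operatorname{Var}f=\int_0^1\mathbb E\,\nabla f(g)\cdot\nabla f(g^t)\,dt. \tag{2}$$
Hence
$$\operatorname{Var}F_N=\beta^2N\int_0^1\mathbb E_t\xi(R)\,dt,\qquad \operatorname{Var}M_N=N\int_0^1\mathbb E_t\xi(R)\,dt, \tag{3}$$
with $\beta=\infty$ in the second formula.

We use two standard facts about the Parisi measure. First, $\mathbb E_1\xi(R)\to\int\xi\,d\mu$ [P1, §3.7]. Second, $0\in\operatorname{supp}\mu$ [AC].

## 3. Small nonzero overlaps are forbidden

**Lemma 4.** Let $\beta<\infty$ and $b=e^{-4\beta^2}/8$. For each $a\in(0,b]$ there are $c_a,C_a>0$ such that
$$\sup_{t\in[0,1]}\mathbb P_t(a\le|R|\le2b)\le C_ae^{-c_aN}.$$

*Proof.* Let $\nu=G\otimes G^t$. Given a deterministic function $\phi\ge0$ of the overlap with $\nu(\phi)>0$, let $\pi=\phi\nu/\nu(\phi)$. Let $\langle\cdot\rangle$ average over independent samples $(\sigma,\tau),(\sigma',\tau')$ from $\pi$, and put
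$$u=R(\sigma,\tau),\quad u'=R(\sigma',\tau'),\quad v=R(\sigma,\tau'),\quad v'=R(\sigma',\tau). \tag{4}$$
The covariance of $H(\sigma)+H^t(\tau)$ and $H(\sigma')+H^t(\tau')$ has $t$-derivative $N(\xi(v)+\xi(v'))$. The expected logarithm of the normalisation of $\nu$ does not depend on $t$. Gaussian interpolation therefore gives
$$\frac d{dt}\mathbb E\log\nu(\phi)=\beta^2N\,\mathbb E\langle\xi(u)-\xi(v)\rangle. \tag{5}$$

We need a lower bound on $\langle\xi(v)\rangle$, which may be negative. Set $Y=\log\nu(e^{-N\xi(R)/4})$. Under $\nu\otimes\nu$, the swapped pairs $(\sigma,\tau')$ and $(\sigma',\tau)$ are independent with law $\nu$. Apply the entropy inequality
$$\pi^{\otimes2}(f)\le \mathrm{KL}(\pi^{\otimes2}|\nu^{\otimes2})+\log\nu^{\otimes2}(e^f)$$
to $f=-N(\xi(v)+\xi(v'))/4$ and divide by two. This gives
$$-\tfrac N4\langle\xi(v)\rangle\le \mathrm{KL}(\pi|\nu)+Y. \tag{6}$$

First take $\phi=e^{-N\xi(R)/4}$. The right side of (6) is then $-\frac N4\langle\xi(u)\rangle$. By (5), $\mathbb EY$ is nonincreasing in $t$.

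At $t=0$, gauge invariance shows that $\mathbb E\nu$ is uniform. So under $\mathbb P_0$ the overlap is the magnetisation of $N$ independent signs. By Jensen's inequality, for all $t$,
$$\mathbb EY\le\log\mathbb E_0e^{NR^2/4}\le\log\sqrt2\le1 .$$

Next take $\phi=\mathbf 1\{a\le|R|\le2a\}$, and let $L(t)=-\mathbb E\log\nu(\phi)=\mathbb E\,\mathrm{KL}(\pi|\nu)$. Jensen's and Hoeffding's inequalities give $L(0)\ge Na^2/2-\log2$. By (5) and (6),
$$L'\ge-8\beta^2Na^3-4\beta^2(L+1).$$
Integrating, and using $a\le b$, we get
$$L(t)+1\ge \tfrac12e^{-4\beta^2}Na^2-2Na^3\ge2bNa^2 .$$

The function $\log\nu(\phi)$ is $4\beta\sqrt N$-Lipschitz in $(g,g')$. Gaussian concentration gives
$$\mathbb E\nu(\phi)\le e^{-L/2}+e^{-L^2/(128\beta^2N)}\le C_ae^{-c_aN}.$$
Finitely many intervals $[2^{-j}b,2^{1-j}b]$, $j\ge0$, cover $[a,2b]$. ∎

## 4. A gap implies chaos at scale 1/N

**Lemma 5.** Let $\beta\in(0,\infty]$ and fix $b\in(0,1)$. Suppose that
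$$\delta:=\sup_t\mathbb P_t(b^2/2\le|R|<b)\le Ce^{-cN}.$$
Then $Q(t):=\mathbb P_t(|R|\ge b)\le C'e^{-c'N(1-t)}$, with $c',C'>0$ independent of $N$ and $t$.

*Proof. Small $t$.* Since $0\le G(\sigma)\le1$ and $\mathbb EG(\sigma)=2^{-N}$, Gaussian hypercontractivity gives
$$\mathbb E\,G(\sigma)G^t(\tau)\le\|G(\sigma)\|_{1+t}\|G(\tau)\|_{1+t}\le4^{-N/(1+t)}.$$
At most $2\cdot4^Ne^{-Nb^2/2}$ pairs have $|R|\ge b$. Thus
$$Q(t)\le2e^{-Nb^2/4}\qquad\text{for }t\le t_0:=b^2/8. \tag{7}$$

*Squaring.* Sample $\sigma$ from $G$. Given $g$, take two independent copies of $g^t$, and sample $\tau,\tau'$ from their respective Gibbs measures. The two copies have correlation $t^2$, so $R(\tau,\tau')$ has law $\mathbb P_{t^2}$.

Condition on $(g,\sigma)$, and write $\mathbb E_*,\mathbb P_*$ for the conditional law. Under it, $\tau$ and $\tau'$ are i.i.d. Put
$$B=\{|R(\sigma,\tau)|\ge b\},\qquad B'=\{|R(\sigma,\tau')|\ge b\},\qquad q=\mathbb P_*(B).$$
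The matrix $A=N^{-1}\mathbb E_*[\mathbf 1_B\,\tau\tau^{\mathsf T}]$ satisfies $\|A\|_{\rm HS}\ge\sigma^{\mathsf T}A\sigma/N\ge b^2q$. Therefore
$$b^4q^2\le\|A\|_{\rm HS}^2=\mathbb E_*[\mathbf 1_B\mathbf 1_{B'}R(\tau,\tau')^2]\le\tfrac14b^4q^2+\mathbb P_*(|R(\tau,\tau')|\ge b^2/2).$$
Take expectations and use $\mathbb Eq^2\ge Q(t)^2$. With $b_1=3b^4/4$ we obtain
$$b_1Q(t)^2\le Q(t^2)+\delta .$$

*Iteration.* It follows that $z(t)=\max\{b_1Q(t)/2,\delta\}$ satisfies $z(t)^2\le z(t^2)$. By (7), $z\le e^{-cN}$ on $[0,t_0]$ for large $N$.

For $t\in(t_0,1)$, let $j$ be minimal with $t^{2^j}\le t_0$. Then $2^{-j}\ge(1-t)/(2\log(1/t_0))$, and
$$z(t)\le z(t^{2^j})^{2^{-j}}\le e^{-c'N(1-t)}.$$
The case $t=1$ is trivial. ∎

## 5. Theorems 1 and 2 at positive temperature

Overlaps close to zero are controlled by a second use of gauge invariance.

**Lemma 6.** For $\beta<\infty$, $\ \mathbb E_tR^2\le C/N+C\,\mathbb E_t|R|^3$.

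*Proof.* Let $f_{ij}(g)=\sum_\sigma G(\sigma)\sigma_i\sigma_j$. Then $\mathbb E_tR^2=N^{-2}\sum_{i,j}\mathbb Ef_{ij}(g)f_{ij}(g^t)$.

Let $i\neq j$. Changing the sign of every $g_S$ with $S\ni i$ changes the sign of $f_{ij}$. So $\hat f_{ij}(\alpha)=0$ unless $\sum_{S\ni i}\alpha_S\ge1$. By (2),
$$\mathbb Ef_{ij}(g)f_{ij}(g^t)\le\sum_{S\ni i}\mathbb E\,\partial_Sf_{ij}(g)\,\partial_Sf_{ij}(g^t). \tag{8}$$
For $i=j$ the left side is $1$ and the right side is $0$.

Let $\langle\cdot\rangle$ average over independent samples $\sigma^1,\sigma^2\sim G$ and $\tau^1,\tau^2\sim G^t$. Then
$$\partial_Sf_{ij}(g)=\beta J_S\langle\sigma^1_i\sigma^1_j(\sigma^1_S-\sigma^2_S)\rangle .$$
Also
$$K_i(\sigma,\tau):=\sum_{S\ni i}J_S^2\sigma_S\tau_S=\frac N2\Big[\xi(R)-\xi\Big(R-\frac{2\sigma_i\tau_i}N\Big)\Big],$$
so $|K_i|\le C(|R|+2/N)^2$. Summing (8) over $i,j$ gives
$$\mathbb E_tR^2\le\frac1N+\frac{\beta^2}N\sum_i\sum_{k,l=1}^2(-1)^{k+l}\,\mathbb E\big\langle\sigma_i^1\tau_i^1R(\sigma^1,\tau^1)K_i(\sigma^k,\tau^l)\big\rangle .$$
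Each $R(\sigma^k,\tau^l)$ has law $\mathbb P_t$. By Hölder's inequality, the last term is at most $C\,\mathbb E_t(|R|+2/N)^3$. ∎

**Upper bounds.** By Lemmas 4 and 5, for every $\varepsilon\in(0,b]$,
$$\mathbb E_t|R|^3\le\varepsilon\,\mathbb E_tR^2+Ce^{-cN(1-t)}+C_\varepsilon e^{-c_\varepsilon N}, \tag{9}$$
where $c,C$ do not depend on $\varepsilon$. Insert (9) into Lemma 6 with a small fixed $\varepsilon$. This proves the displayed bound of Theorem 2.

Now insert that bound into (9). Since $\varepsilon$ is arbitrary, there is a sequence $\eta_N\to0$ such that
$$\mathbb E_t|R|^3\le Ce^{-cN(1-t)}+\eta_N/N\qquad\text{for all }t\in[0,1]. \tag{10}$$
By (3), $\operatorname{Var}F_N\le C$.

**The case $\beta\le\beta_c$.** Let $A_d=\sum_{|\alpha|=d}\hat F_N(\alpha)^2$. Then
$$\beta^2N\,\mathbb E_t\xi(R)=\sum_{d\ge1}dA_dt^{d-1}. \tag{11}$$
In particular $\mathbb E_t\xi(R)\le\mathbb E_1\xi(R)$, which tends to $0$ because $\mu=\delta_0$. Splitting (3) at $t=1-s/N$ and using (10) gives $\limsup_N\operatorname{Var}F_N\le Ce^{-cs}$ for every $s>0$.

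**The case $\beta>\beta_c$.** Now $\mathbb E_1\xi(R)\ge c$ for large $N$, so $cN\le\sum dA_d\le CN$. The Hessian of $F_N$ is positive semidefinite with trace at most $\beta^2N$. Hence
$$\sum d(d-1)A_d=\mathbb E\|\nabla^2F_N\|_{\rm HS}^2\le\beta^4N^2 .$$
By Cauchy–Schwarz,
$$\operatorname{Var}F_N=\sum_{d\ge1}A_d\ge\frac{(\sum dA_d)^2}{\sum d^2A_d}\ge c .$$
Finally, apply Jensen's inequality to (11) with weights proportional to $dA_d$. This gives $\mathbb E_tR^2\ge\mathbb E_t\xi(R)\ge c\,t^{CN}$, which stays away from zero when $N(1-t)$ is bounded.

This proves Theorem 1(a), and Theorem 2 for $\beta<\infty$. ∎

## 6. The ground state

In this section $\beta=\infty$ and $\xi$ is as in Theorem 1(b). Thus $|\xi(x)|\le x^4$ and $|\xi'(x)|\le C|x|^3$. Write $M,M',M^t$ for the maxima of $H,H',H^t$.

The constants of Lemma 4 degenerate as $\beta\to\infty$, so the gap needs a different proof. We begin with independent systems.

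**Lemma 7.** For $N^{-1/2}\le\lambda\le1$, the variable
$$\Lambda(\lambda)=\max_{\sigma,\tau}\{H(\sigma)+H'(\tau)+\lambda N|R(\sigma,\tau)|\}-M-M'$$
satisfies $\mathbb E\Lambda(\lambda)\le C(\lambda^2N+\sqrt N)$.

*Proof.* Let $U_\delta=\{(\sigma,\tau):H(\sigma)+H'(\tau)\ge M+M'-\delta N\}$. Take further independent copies $H'',H'''$ and put $W(\sigma,\tau)=H''(\sigma)+H'''(\tau)$. For $s>0$,
$$\max(H+sH'')+\max(H'+sH''')\ge M+M'-\delta N+s\max_{U_\delta}W .$$
The left side has mean $2\sqrt{1+s^2}\,\mathbb EM$. Choosing $s=\sqrt\delta$ gives $\mathbb E\max_{U_\delta}W\le C\sqrt\delta N$.

Let $\rho$ be an independent uniform point of $\Sigma_N$, and put $X(\sigma,\tau)=|\sum_i\rho_i\sigma_i\tau_i|$. By gauge invariance of $H'$, $\max_{U_\delta}N|R|$ has the law of $\max_{U_\delta}X$. The canonical distance $d$ of $W$ satisfies
$$d\big((\sigma,\tau),(\sigma',\tau')\big)^2\ge2N\big(2-|R(\sigma,\sigma')|-|R(\tau,\tau')|\big)\ge\min_\pm\|\sigma\tau\pm\sigma'\tau'\|_2^2 .$$
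By Hoeffding's inequality, $\mathbb P(|X(x)-X(y)|>r)\le2e^{-r^2/(2d(x,y)^2)}$ for all pairs $x,y$.

Under this increment bound, Talagrand's comparison theorem [T, Ch. 2] states that
$$\mathbb E\max_{x,y\in U}|X(x)-X(y)|\le C\,\mathbb E\max_UW$$
for every fixed index set $U$. Apply it conditionally on $H,H'$, and note that $\mathbb EX(x)\le\sqrt N$ for each $x$. We get
$$\mathbb E\max_{U_\delta}|R|\le N^{-1/2}+C\sqrt\delta .$$

Put $\delta_j=4^j\lambda^2$ and $r_j=\max_{U_{\delta_j}}|R|$. By Markov's inequality, $\mathbb P(\lambda r_j>\delta_{j-1})\le C2^{-j}$. So there is a constant $j_0$ such that, with probability at least $1/2$,
$$r_{j_0}\le C\lambda\qquad\text{and}\qquad\lambda r_j\le\delta_{j-1}\ \text{ for all }j>j_0 .$$
On this event, pairs outside $U_{\delta_{j_0}}$ contribute at most $0$ to $\Lambda$, so $\Lambda\le C\lambda^2N$. Since $\Lambda$ is $C\sqrt N$-Lipschitz in $(g,g')$, its mean is within $C\sqrt N$ of its median. ∎

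**Lemma 8.** There are $b\in(0,1/2)$ and $K,c>0$ such that, for $KN^{-1/4}\le a\le b$ and all $t$,
$$\mathbb P_t(a\le|R|\le2a)\le e^{-cNa^4}.$$

*Proof.* Define a set of pairs by $\mathcal A=\{|R|\le2a\}$ if $\xi$ is even, and $\mathcal A=\{R\le2a\}$ if $\xi$ is odd. Let $\varepsilon\in(0,1/2)$, to be chosen in Step 4. Until then, constants do not depend on $\varepsilon$.

For $(x,\lambda)\in[1,2]\times[\varepsilon a,2\varepsilon a]$ put
$$X(\sigma,\tau)=H(\sigma)+xH^t(\tau)+\lambda N|R(\sigma,\tau)| .$$
Let $\Gamma_t$ be the average of $\max_{\mathcal A}X-M-xM^t$ over this rectangle.

*Step 1: interpolation.* Let $\Psi=\theta^{-1}\mathbb E\log\sum_{\mathcal A}e^{\theta X}$. We will let $\theta\to\infty$ with $N$ fixed. Let $\langle\cdot\rangle$ average over two independent samples from the corresponding Gibbs measure on $\mathcal A$. In the notation (4),
$$\partial_t\Psi=\tfrac12x\theta N\,\mathbb E\langle D\rangle,\qquad D=\xi(u)-\xi(v)+\xi(u')-\xi(v'). \tag{12}$$
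Define
$$w=R(\tau,\tau'),\qquad y=\frac{x(H^t(\tau)-H^t(\tau'))}{\lambda N},\qquad z=|y|+\big||u|-|u'|\big|,$$
$$\Delta=\frac{2\max_{\mathcal A}X-X(\sigma,\tau)-X(\sigma',\tau')}{\lambda N}\ge0 .$$

*Step 2: a pointwise bound.* We claim that
$$D\le C\big(a^3(1-\xi(w))+z^2+\Delta\big). \tag{13}$$

Suppose $\xi$ is even. Then $|u|,|u'|\le2a$. Both $|u|-|v|$ and $|u'|-|v'|$ are at most $1-|w|\le1-\xi(w)$. So $D\le2\xi'(2a)(1-\xi(w))$, which gives (13).

Suppose $\xi$ is odd, and hence nondecreasing. If $v<0$, then $(\sigma,\tau')\in\mathcal A$, so $X(\sigma,\tau')\le\max_{\mathcal A}X$. The same reasoning applies to $v'$. Rearranging,
$$v<0\ \Rightarrow\ |v|\le|u|+y+\Delta,\qquad v'<0\ \Rightarrow\ |v'|\le|u'|-y+\Delta. \tag{14}$$
Let $h$ equal $\xi$ on $[0,1]$, vanish on $(-\infty,0]$, and continue along its tangent on $[1,\infty)$. Then $h$ is nondecreasing, and $h'$ is bounded and Lipschitz. If $u,u'\le0$, then (14) and Taylor's formula give
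$$\begin{aligned}D&\le h(|u|+y+\Delta)-h(|u|)+h(|u'|-y+\Delta)-h(|u'|)\\&\le y\big(h'(|u|)-h'(|u'|)\big)+Cy^2+C\Delta\le C(z^2+\Delta).\end{aligned}$$

Otherwise one of $u,u'$ lies in $(0,2a]$, so $|u|,|u'|\le2a+z$. By (14), $v,v'\ge-r$, where $r=2a+2z+\Delta$. The term $\xi(u)-\xi(v)$ is positive only if $-r\le v<u\le r$. Also $|u-v|\le1-w\le2(1-\xi(w))$. The same holds for $u',v'$. Hence
$$D\le Cr^3\min\{1-\xi(w),\,r\}.$$
If $z+\Delta\le a$, this is at most $Ca^3(1-\xi(w))$. If $z+\Delta>a$, then, since also $D\le4$, we have $D\le C\min\{1,(z+\Delta)^4\}\le C(z^2+\Delta)$. This proves (13).

*Step 3: the three terms of (13).* Integration by parts in $g'$ gives
$$x\theta N\sqrt{1-t^2}\;\mathbb E\langle1-\xi(w)\rangle=\mathbb E\langle H'(\tau)\rangle\le CN .$$
So the first term contributes at most $CNa^3/\sqrt{1-t^2}$ to (12). This is integrable in $t$.

For the second term,
$$\theta\,\mathbb E\langle y^2\rangle=\frac{2x^2\,\partial_x^2\Psi}{\lambda^2N^2},\qquad \theta\,\mathbb E\langle(|u|-|u'|)^2\rangle=\frac{2\,\partial_\lambda^2\Psi}{N^2}.$$
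Both second derivatives are nonnegative, and $|\partial_x\Psi|,|\partial_\lambda\Psi|\le CN$. So the average of $\theta N\,\mathbb E\langle z^2\rangle$ over the rectangle is at most $C(\varepsilon a)^{-2}$.

For the third term, write $\ell=\max_{\mathcal A}X-X$. Then $\theta\langle\ell\rangle\le\sum_{\mathcal A}\theta\ell e^{-\theta\ell}$. This is at most $|\mathcal A|$ and tends to $0$ as $\theta\to\infty$. By dominated convergence, the third term vanishes in the limit.

*Step 4: conclusion.* Average (12) over the rectangle, integrate in $t$, and let $\theta\to\infty$. Since $x\ge1$, we have $\Gamma_0\le\Lambda(2\varepsilon a)$. If $K\ge1/\varepsilon$, Lemma 7 gives
$$\mathbb E\Gamma_t\le C\big(\varepsilon^2a^2N+\sqrt N+Na^3+(\varepsilon a)^{-2}\big).$$
Choose $\varepsilon$ small, then $b$ small and $K$ large. For $KN^{-1/4}\le a\le b$ the right side is then at most $\varepsilon a^2N/2$.

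If maximisers of $H$ and $H^t$ have $a\le|R|\le2a$, they form a pair in $\mathcal A$, so $\Gamma_t\ge\varepsilon a^2N$. As $\Gamma_t$ is $C\sqrt N$-Lipschitz in $(g,g')$, this has probability at most $e^{-cNa^4}$. ∎

**Proof of Theorem 1(b), and of Theorem 2 for $\beta=\infty$.** Lemma 8 verifies the hypothesis of Lemma 5. Summing over the scales $a=2^jKN^{-1/4}\le b$, $j\ge0$, we get
$$\mathbb E_tR^4\le\frac{K^4}N+\sum_a16a^4e^{-cNa^4}+\mathbb P_t(|R|\ge b)\le\frac CN+Ce^{-cN(1-t)} .$$
By (3), $\operatorname{Var}M_N\le C$.

The lower bound is a known consequence of Gaussian anti-concentration. For centred jointly Gaussian $X_j$ of common variance $s^2$, [CCK, Theorem 3] states that
$$\sup_x\mathbb P\big(|\max_jX_j-x|\le r\big)\le\frac{4r}s\Big(1+\frac{\mathbb E\max_jX_j}s\Big).$$
For $H$ the right side is at most $Cr$. Hence $\operatorname{Var}M_N\ge c$. ∎

## 7. The stable limit

Let $\beta<\infty$, let $b$ be as in Lemma 4, and let $\langle\cdot\rangle$ average over independent samples from $G$.

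The Ghirlanda–Guerra identities determine the relative weights of the blocks. They say nothing about a random factor common to all blocks. The following Poincaré inequality rules out such a factor.

**Lemma 9.** Let $\Phi_N(g)$ be $C^1$, with $\nabla\Phi_N=\beta\langle V_N(g,\sigma)J(\sigma)\rangle$ and $|V_N|\le K$. Then
$$\limsup_N\operatorname{Var}\Phi_N\le C\limsup_N\mathbb E\big\langle V_N(g,\sigma^1)V_N(g,\sigma^2)\xi(R_{12})\big\rangle,$$
where $C$ does not depend on $K$.

*Proof.* Put $n_N(t)=(\beta^2N)^{-1}\mathbb E\,\nabla\Phi_N(g)\cdot\nabla\Phi_N(g^t)$. The limsup on the right of the claim is $D:=\limsup_Nn_N(1)$. By (10),
$$n_N(t)\le K^2\big(Ce^{-cN(1-t)}+\eta_N/N\big). \tag{15}$$
By (2), $n_N$ is a power series with nonnegative coefficients. Hölder's inequality gives $n_N(t)\le n_N(1)^{1-1/k}n_N(t^k)^{1/k}$ for $k\ge2$. So, for fixed $s\ge0$,
$$\limsup_Nn_N(1-s/N)\le D^{1-1/k}(CK^2)^{1/k}e^{-cs}.$$
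Letting $k\to\infty$ bounds the left side by $De^{-cs}$.

By (2), $\operatorname{Var}\Phi_N=\beta^2\int_0^Nn_N(1-s/N)\,ds$. Use the reverse Fatou lemma on $[0,s_0]$ and (15) on $[s_0,N]$, then let $s_0\to\infty$. This gives the bound $\beta^2D/c$. ∎

**Proof of Theorem 3.**

*Step 1: the blocks.* By Lemma 4 and (GG), $\mu((0,2b))=0$. Since $0\in\operatorname{supp}\mu$ and $\mu\ne\delta_0$, we have $0<m<1$.

Put $\psi(\sigma,\tau)=\mathbf 1\{|R(\sigma,\tau)|\ge b\}$ and consider a subsequential limit of the overlap array. Panchenko's theorem [P2] states that a positive semidefinite, weakly exchangeable array satisfying the Ghirlanda–Guerra identities is ultrametric. Applied to $(R_{ll'}^2)$, it shows that $|R_{ll'}|\ge b$ is an equivalence relation in the limit.

By (1), given the partition of the first $n$ samples, sample $n+1$ joins a class of size $j$ with probability $(j-m)/n$. This is the Chinese restaurant process with parameters $(m,0)$.

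That partition has the following description [Pi, Chs. 3–4]. Let $(W_\alpha)$ be a Poisson process on $(0,\infty)$ with intensity $m\,x^{-1-m}dx/\Gamma(1-m)$. Put $T=\sum W_\alpha$ and $w_\alpha=W_\alpha/T$. Then $\mathbb Ee^{-zT}=e^{-z^m}$, and the partition is generated by sampling labels independently from $(w_\alpha)$.

The limit is the same along every subsequence, and $b$ is not an atom of $\mu$. So the array $(\psi(\sigma^l,\sigma^{l'}))$ converges in law. Consequently, any finite family of Gibbs averages of functions of finitely many entries converges jointly in law to the corresponding averages under $(w_\alpha)$. Indeed, these averages are bounded, and their mixed moments are expectations of functions of the array.

*Step 2: a functional with small gradient.* Fix $n$. Put
$$P(x)=\sum_{j=0}^{n-1}(1-x)^j,\qquad w(\sigma)=\sum_\tau G(\tau)\psi(\sigma,\tau),\qquad \kappa=\langle P(w(\sigma))\rangle\in[1,n],$$
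and let $\Phi_N=F_N+m^{-1}\log\kappa$. Since $\nabla G(\sigma)=\beta G(\sigma)(J(\sigma)-\langle J\rangle)$, we have $\nabla\Phi_N=\beta\langle VJ\rangle$, where
$$V(\sigma)=1+\frac{B(\sigma)-\langle B\rangle}{m\kappa},\qquad B(\sigma)=P(w(\sigma))+\sum_\tau G(\tau)P'(w(\tau))\psi(\sigma,\tau).$$
The function $|V|$ is bounded by some $K=K(n,m)$. Using $|V(\sigma^1)V(\sigma^2)|\le\frac12(V(\sigma^1)^2+V(\sigma^2)^2)$, we get
$$\langle V(\sigma^1)V(\sigma^2)\xi(R_{12})\rangle\le\langle V^2w\rangle+K^2\big\langle|R_{12}|^3\mathbf 1\{|R_{12}|<b\}\big\rangle .$$
The mean of the last term tends to $0$ by Lemma 4. The term $\langle V^2w\rangle$ is a bounded continuous function of finitely many Gibbs averages of the kind treated in Step 1.

In the limit, a sample with label $\alpha$ has $w=w_\alpha$ and $B=P(w_\alpha)+w_\alpha P'(w_\alpha)=n(1-w_\alpha)^{n-1}$. So $\kappa$ and $\langle B\rangle$ become
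$$\kappa_n=\sum_\alpha\big(1-(1-w_\alpha)^n\big),\qquad s_n=\sum_\alpha nw_\alpha(1-w_\alpha)^{n-1}.$$
We have $s_n\le\kappa_n$, and each summand of $s_n$ is at most $1$. Thus $\langle V^2w\rangle$ becomes
$$\sum_\alpha\Big[w_\alpha\Big(1-\frac{s_n}{m\kappa_n}\Big)+\frac{nw_\alpha(1-w_\alpha)^{n-1}}{m\kappa_n}\Big]^2\le2\Big(1-\frac{s_n}{m\kappa_n}\Big)^2+\frac2{m^2\kappa_n}=:d_n .$$
Lemma 9 gives
$$\limsup_N\operatorname{Var}\big(F_N+m^{-1}\log\kappa\big)\le C\,\mathbb Ed_n, \tag{16}$$
with $C$ independent of $n$.

*Step 3: letting $n\to\infty$.* By the law of large numbers for Poisson processes, almost surely
$$\mathcal N(x):=\#\{\alpha:w_\alpha>x\}\sim\frac{(Tx)^{-m}}{\Gamma(1-m)}\qquad(x\downarrow0).$$
Hence
$$\kappa_n=\int_0^1n(1-x)^{n-1}\mathcal N(x)\,dx\sim T^{-m}n^m. \tag{17}$$
Moreover $s_n=n(\kappa_n-\kappa_{n-1})$, and the differences $\kappa_n-\kappa_{n-1}$ decrease. The monotone density theorem gives $s_n/\kappa_n\to m$. So $d_n\to0$ almost surely. Since the $d_n$ are uniformly bounded, $\mathbb Ed_n\to0$.

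Let $\zeta_n=-m^{-1}(\log\kappa_n-\mathbb E\log\kappa_n)$. For fixed $n$, $\log\kappa$ is bounded and converges in law to $\log\kappa_n$. By (16),
$$\limsup_NW_2(F_N-\mathbb EF_N,\zeta_n)\le(C\,\mathbb Ed_n)^{1/2}\xrightarrow[n\to\infty]{}0 .$$
Thus the laws of the $\zeta_n$ form a $W_2$-Cauchy sequence. Their limit is centred, and $F_N-\mathbb EF_N$ converges to it.

By (17), a deterministic translate of $\zeta_n$ converges almost surely to $\log T$. The limit is therefore the law of $\log T-\mathbb E\log T$.

Finally, $\mathbb ET^s=\Gamma(1-s/m)/\Gamma(1-s)$ for $s<m$. Differentiating its logarithm twice at $s=0$ gives $\operatorname{Var}\log T=\frac{\pi^2}6(m^{-2}-1)$. ∎
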